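\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[totalwidth=14cm,top=1.25in,bottom=1.25in,hmarginratio=1:1]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\ddb}{i\partial\bar\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Collapsing the Hitchin moduli space via area bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By comparing the energy of a Higgs bundle with the flat area of its spectral curve, we prove that the tangent cone at infinity of Hitchin's hyperk\"ahler metric is the Hitchin base, in every rank and coprime degree.
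\end{abstract}

\maketitle

\section*{Introduction}

Let $\Sigma$ be a closed Riemann surface of genus at least two, and let $n\geq 2$ and $d$ be coprime integers. The moduli space $\M$ of stable Higgs bundles of rank $n$ and degree $d$ on $\Sigma$ carries a complete hyperk\"ahler metric $g$, discovered by Hitchin \cite{Hit87a}. The characteristic polynomial of the Higgs field defines a proper map $H:\M\to\B$ onto a complex vector space, whose dimension we call $N$. Outside a hypersurface in $\B$, the \emph{discriminant}, the fibers of $H$ are tori \cite{Hit87b}. The metric $g$ is defined through the solutions of Hitchin's equations, and it is a long-standing problem to describe its geometry at infinity.

Gaiotto, Moore and Neitzke \cite{GMN} predicted that, far out and away from the discriminant, $g$ is very close to a \emph{semi-flat} metric. This is built from flat metrics on the fibers and a \emph{special K\"ahler} metric $g_\B$ on the complement $\B^\circ$ of the discriminant. Convergence to the semi-flat metric was established, in increasing strength and generality, by Mazzeo--Swoboda--Weiss--Witt \cite{MSWW}, Dumas--Neitzke \cite{DN}, Fredrickson \cite{Fre} and Mochizuki \cite{Moc}. He--Horn--Li \cite{HHL} treat the restriction of $g$ to certain singular strata in rank two. There is a complete description for the parabolic moduli space of the four-punctured sphere \cite{FMSW}, where the discriminant is a single point.

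On a closed surface these theorems concern rays $(E,t\Phi)$ with a spectral curve of a prescribed type. They do not determine the shape of $\M$ in the large, because the discriminant itself runs out to infinity. The region above it contains fibers with reducible and non-reduced spectral curves. A priori it could have diameter comparable to its distance from the origin, or provide shortcuts between regular points. The expectation is that neither happens, so that $\M$ seen from far away is the cone $\B$. To our knowledge this was open for every $\Sigma$ and $n$.

We prove it using an idea that Evans, Ouyang and Tamburelli employ to compactify the $G_2'$-Hitchin component, following \cite{Wolf,OT}. They show that the induced metric of an almost-complex curve dominates a flat metric, and that the two areas differ by at most a multiple of the Euler characteristic \cite[Lemma 2.5 and Proposition 2.6]{EOT}. Such a bound is unaffected when zeros of the differential collide. We establish its analogue for Higgs bundles with arbitrary spectral data. If $\lambda_1,\dots,\lambda_n$ are the roots of $b\in\B$, viewed as multivalued one-forms, the \emph{flat area} of $b$ is
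\[ r(b)^2=\int_\Sigma\sum_{j} i\lambda_j\wedge\bar\lambda_j, \]
and the bound reads
\[ r(H(E,\Phi))^2\ \leq\ \|\Phi\|^2_{L^2}\ \leq\ r(H(E,\Phi))^2+\frac{n^3-n}{6}\,\pi|\chi(\Sigma)|. \]
Now $\frac12\|\Phi\|^2_{L^2}$ is the moment map of the circle action on $\M$. The area bound therefore becomes an estimate for the K\"ahler potentials of the rescaled metrics, valid on all of $\M$. From it we obtain the following.

\begin{bigthm}\label{thm:A}
Let $\M$ be the moduli space of stable Higgs bundles of coprime rank and degree on $\Sigma$, with or without fixed determinant.
\begin{enumerate}[label=\textnormal{(\roman*)},itemsep=1ex]
\item The metric completion of $(\B^\circ,g_\B)$ is $\B$ with its usual topology. It is a metric cone with radial function $r$ over a sphere $S^{2N-1}$, and the discriminant has Hausdorff dimension at most $2N-2$ in it.
\item There are $C,\varepsilon>0$ such that, for all $R\geq1$ and all $x,y\in\M$ whose Higgs fields have norm at most $R$,
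\[ \big|\dist_\M(x,y)-\dist_\B(H(x),H(y))\big|\leq CR^{1-\varepsilon}. \]
In particular, $\B$ is the unique tangent cone at infinity of $\M$.
\item If $V$ is the volume of a smooth fiber, the ball of radius $R$ about a fixed point of $\M$ has volume
\[ \frac{\pi^N V}{N!\,\prod_{k=2}^n k^{(2k-1)|\chi(\Sigma)|/2}}\,R^{2N}+O(R^{2N-1}). \]
\end{enumerate}
\end{bigthm}

In a different complex structure, $\M$ is a twisted character variety and $H$ is a special Lagrangian torus fibration \cite{HT}. Theorem \ref{thm:A} is then the collapse predicted for compact Calabi--Yau manifolds by Gross--Wilson \cite{GW} and Kontsevich--Soibelman \cite{KS}. For compact hyperk\"ahler manifolds with a Lagrangian fibration, it was proved by Gross--Tosatti--Zhang \cite{GTZ} and Tosatti--Zhang \cite{TZ}; see also Song--Tian--Zhang \cite{STZ}. Those proofs begin with a uniform estimate for the Monge--Amp\`ere equation on a compact manifold, for which the area bound is our substitute. We assume coprimality so that $\M$ is a complete manifold, and we make no claim about the singular moduli spaces.

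\section{Background material}

\subsection{The Hitchin Metric}\label{subsec:metric}
Let $\K$ be the canonical bundle of $\Sigma$ and write $\chi=\chi(\Sigma)$. A stable Higgs bundle $(E,\Phi)$ of rank $n$ and degree $d$ has a Hermitian metric solving
\begin{equation}\label{eq:Hitchin}
 i\big(F+[\Phi,\Phi^*]\big)=\frac{2\pi d}{n}\,\omega_\Sigma\,\mathrm{Id},
\end{equation}
where $\omega_\Sigma$ is a fixed area form of total area one \cite{Hit87a,Sim}. We set
\[ \|\Phi\|^2=\int_\Sigma i\tr(\Phi\wedge\Phi^*),\qquad \mu=\tfrac12\|\Phi\|^2 . \]
The metric $g$ is the quotient of the flat metric $\|\dot A^{0,1}\|^2+\|\dot\Phi\|^2$. The Hitchin base is $\B=\bigoplus_{k=1}^nH^0(\K^k)$. When the determinant is fixed, $\Phi$ is trace-free and the summand $k=1$ is omitted. We use the following standard facts \cite{Hit87a,Hit87b,BNR,Nit}.

\begin{enumerate}[label=(H\arabic*),itemsep=1ex]
\item $\M$ is a connected complex manifold of dimension $2N$, and $g$ is complete and hyperk\"ahler, hence Ricci-flat. We write $\omega$ for its K\"ahler form and $\Omega$ for its holomorphic symplectic form. The volume form $\nu$ is a constant multiple of $\Omega^N\wedge\bar\Omega^N$.
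\item The action $\sigma_t(E,\Phi)=(E,t\Phi)$ of $\C^*$ is holomorphic, and $\sigma_t^*\Omega=t\Omega$. The gradient flow of $\mu$ at time $s$ is $\sigma_{e^s}$. Since $\nabla\mu$ is an orthogonal projection of $(0,\Phi)$, we have $|\nabla\mu|\leq\|\Phi\|$.
\item The map $H$ is holomorphic, proper and surjective. It is equivariant when $\C^*$ acts on $H^0(\K^k)$ with weight $k$. The discriminant, where the spectral curve is singular, is the zero set of a polynomial $D$. On $\M^\circ=H^{-1}(\B^\circ)$ the map $H$ is a submersion, and its fibers $\M_b$ are connected complex tori, Lagrangian for $\Omega$.
\end{enumerate}

For $t\geq1$ we consider the metrics
\[ g_t=t^{-2}\sigma_t^*g, \]
with K\"ahler forms $\omega_t$ and distance functions $\dist_t$. The space $(\M,g_t)$ is isometric to $(\M,t^{-2}g)$. Its holomorphic symplectic form is $\Omega/t$, its K\"ahler class is $t^{-2}[\omega]$, and its volume form is a constant multiple of $\nu$. We always integrate against the fixed measure $\nu$.

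The function $r$ is positive away from the origin and satisfies $r(t\cdot b)=|t|r(b)$. The roots of a monic polynomial of degree $n$ are locally $\frac1n$-H\"older in its coefficients, so $r^2$ is locally $\frac1n$-H\"older on $\B$. In particular $r$ is continuous and proper. On $\B^\circ$ it is smooth, because $r^2$ is the integral of a smooth form over a smooth family of spectral curves. We put
\[ \rho=r\circ H,\qquad \M(s)=\{\rho\leq s\}. \]
Each $\M(s)$ is compact.

\subsection{The Special K\"ahler Metric}\label{subsec:SK}
For $b\in\B^\circ$, the class $[\omega]$ contains a unique flat K\"ahler metric on $\M_b$. Its volume $V$ does not depend on $b$. A real covector $\xi$ at $b$ determines a vector field $X_\xi$ along $\M_b$ by $\mathrm{Re}\,\Omega(X_\xi,\cdot)=H^*\xi$. This field is tangent to $\M_b$ and holomorphic, hence invariant under translations. The special K\"ahler metric $g_\B$ is defined by
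\[ |\xi|_\B=|X_\xi|_{\mathrm{flat}}. \]
It has nonnegative Ricci curvature, since its Ricci form is $-\ddb\log\det\mathrm{Im}\,\tau$ for a local period matrix $\tau$ of the fibers; see \cite{Freed}.

For a function $\varphi$ on $\M^\circ$, we write $\overline{\varphi}(b)$ for its mean over $\M_b$ with respect to Haar measure.

\begin{lemma}\label{lem:average}
We have $\int_\M\varphi\,d\nu=V\int_{\B^\circ}\overline\varphi\,d\!\vol_\B$. Moreover, for every $t\geq1$,
\[ \overline{|X_\xi|^2_{g_t}}=t^{-2}|X_\xi|^2_{\mathrm{flat}},\qquad \overline{|H^*\xi|^2_{g_t}}=|\xi|_\B^2 . \]
\end{lemma}

\begin{proof}
We have $\nu=(\mathrm{Re}\,\Omega)^{2N}/(2N)!$, and the fibers are Lagrangian. Hence $\nu$ is the product of $H^*\!\vol_\B$ with the flat volume form of the fibers, which gives the first claim. Averaging $\omega_t|_{\M_b}$ over translations gives the flat form in the class $t^{-2}[\omega]$, which is the second. Finally, $\mathrm{Re}\,\Omega/t$ is one of the K\"ahler forms of $g_t$, so $|H^*\xi|_{g_t}=t|X_\xi|_{g_t}$.
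\end{proof}

\subsection{Comparison Geometry}\label{subsec:comparison}
We need three facts about a complete manifold of dimension $m$ with nonnegative Ricci curvature. Metric balls are denoted $\Ball(x,s)$.

\begin{enumerate}[label=(\roman*),itemsep=1ex]
\item \emph{Bishop--Gromov inequality.} The ratio $s^{-m}\vol\Ball(x,s)$ is nonincreasing in $s$.
\item \emph{Gradient estimate} \cite{CY}. If $u$ is harmonic on $\Ball(x,1)$, then $|\nabla u|(x)\leq C_m\sup|u|$.
\item \emph{Segment inequality} \cite[Theorem 2.11]{CC}. Let $\gamma_{xy}$ be the minimizing geodesic from $x$ to $y$, which is unique for almost every pair. For every Borel function $e\geq0$,
\[ \iint_{\Ball(z,s)^2}\Big(\int_{\gamma_{xy}}e\Big)\,dx\,dy\leq C_m\,s\,\vol\Ball(z,s)\int_{\Ball(z,2s)}e . \]
\end{enumerate}

These statements are unchanged when the measure is multiplied by a constant, so they hold for $(\M,g_t,\nu)$ uniformly in $t$.

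We also note that $\gamma_{xy}\subset\M^\circ$ for almost every pair. Indeed, $\M\setminus\M^\circ$ is a countable union of submanifolds of real codimension at least two. For $x\in\M^\circ$, the directions at $x$ of geodesics meeting this set before the cut locus therefore form a null set.

\section{Main results}

As in \cite{EOT}, the starting point is a comparison of areas (Proposition \ref{prop:area}). Integrating it along the $\C^*$-action controls the distance to a base point (Lemma \ref{lem:radial}) and the potentials of $\omega_t$ (Lemma \ref{lem:potential}). We deduce that $H$ is almost $1$-Lipschitz on average (Proposition \ref{prop:horizontal}), and that every $1$-Lipschitz function on $\M$ is close on average to a function on the base (Lemma \ref{lem:descend}). These give the two inequalities between distances for most pairs of points. The Bishop--Gromov inequality extends them to all pairs (Lemma \ref{lem:upgrade}), so the singular fibers never have to be examined.

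Throughout this section we fix a Euclidean norm on $\B$. The letters $C,c$ denote positive constants that may change from line to line. They never depend on $t$, or on the parameters $\eta$ and $s$ introduced below.

\begin{prop}[Area Bounds]\label{prop:area}
Let $C_0=\frac{n^3-n}{12}\pi|\chi|$. On all of $\M$,
\[ \tfrac12\rho^2\leq\mu\leq\tfrac12\rho^2+C_0 . \]
\end{prop}

\begin{proof}
By continuity we may assume $(E,\Phi)\in\M^\circ$. Choose a connected branched cover $p:\Sigma'\to\Sigma$, of degree $m$, on which the eigenvalues of $\Phi$ become $n$ distinct sections of $p^*\K$. Each ordering $\lambda_1,\dots,\lambda_n$ of them determines a flag of $\Phi$-invariant subbundles
\[ 0=E_0\subset E_1\subset\dots\subset E_n=p^*E \]
such that $\Phi$ acts on $L_k=E_k/E_{k-1}$ by $\lambda_k$. In a unitary frame adapted to the flag, $p^*\Phi$ is upper triangular with diagonal entries $\lambda_k$. Therefore
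\begin{equation}\label{eq:defect}
 m\big(\|\Phi\|^2-\rho^2\big)=\sum_{j<l}\|\Phi_{jl}\|^2,
\end{equation}
where the norms on the right are taken over $\Sigma'$. This proves the lower bound.

Let $P_k$ be the orthogonal projection onto $E_k$. Curvature decreases in subbundles, so $2\pi\deg E_k\leq\int_{\Sigma'}i\tr(P_kF)$. Also
\[ \int_{\Sigma'}i\tr\big(P_k[\Phi,\Phi^*]\big)=\sum_{j\leq k<l}\|\Phi_{jl}\|^2. \]
The pullback of \eqref{eq:Hitchin} now gives
\begin{equation}\label{eq:CW}
 \sum_{j\leq k<l}\|\Phi_{jl}\|^2\leq2\pi\Big(\frac{kmd}{n}-\deg E_k\Big)=\frac{2\pi}{n}\sum_{j\leq k<l}(\deg L_l-\deg L_j).
\end{equation}

Exchange $\lambda_k$ and $\lambda_{k+1}$ in the ordering. Only the $k$-th member of the flag changes, and we call the new $k$-th quotient $L_k'$. On the rank two bundle $E_{k+1}/E_{k-1}$, the map $\Phi-\lambda_k$ is nonzero, vanishes on $L_k$, and takes values in $L'_k\otimes p^*\K$. It induces a nonzero map $L_{k+1}\to L_k'\otimes p^*\K$, whence
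\[ \deg L_{k+1}\leq\deg L_k'+m|\chi| . \]
If $\ell_k$ is the mean of $\deg L_k$ over all $n!$ orderings, it follows that $\ell_{k+1}-\ell_k\leq m|\chi|$.

We sum \eqref{eq:CW} over $k$ and average over the orderings. Every term of \eqref{eq:defect} occurs at least once on the left. Since $\sum_{j\leq k<l}(l-j)=nk(n-k)/2$, we obtain
\[ \|\Phi\|^2-\rho^2\leq\pi|\chi|\sum_{k=1}^{n-1}k(n-k)=\frac{n^3-n}{6}\,\pi|\chi| . \qedhere \]
\end{proof}

\begin{rmk}
The argument applies in any degree. Its constant is attained by the Fuchsian point of the Hitchin section, where $\rho=0$. Inequality \eqref{eq:CW} is the Chern--Weil estimate of \cite{Sim}, used as in the proofs of Arakelov inequalities for variations of Hodge structure. For related bounds, see \cite{Wolf} for the Hitchin section in rank two, \cite{QLi} for nilpotent Higgs fields, and \cite{SS} for the comparison with the flat metric along rays.
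\end{rmk}

Fix a point $o\in\M$ with vanishing Higgs field. It is fixed by every $\sigma_t$.

\begin{lemma}\label{lem:radial}
There is $C_1$ such that $\rho\leq\dist_t(o,\cdot)\leq\rho+C_1/t$ for all $t\geq1$.
\end{lemma}

\begin{proof}
By homogeneity it suffices to treat $t=1$. By (H2) the function $\|\Phi\|$ is $1$-Lipschitz, so $\dist_1(o,\cdot)\geq\|\Phi\|\geq\rho$. Now let $R=\rho(x)\geq1$. By (H2) and Proposition \ref{prop:area}, the path $\tau\mapsto\sigma_\tau x$, for $1/R\leq\tau\leq1$, has speed at most
\[ \frac{1}{\tau}\sqrt{\tau^2R^2+2C_0}\leq R+\frac{C_0}{\tau^2R}. \]
Its length is thus at most $R+C_0$, and it begins in the compact set $\M(1)$.
\end{proof}

We now fix
\[ a=2+C_1,\qquad A=2(a+C_1)+2 . \]
By Lemma \ref{lem:radial}, a unit $g_t$-ball centered in $\M(1)$ lies in $\M(a)$. The set $\M(a)$ lies in a $g_t$-ball about $o$ whose double lies in $\{\rho<A\}$. In particular, minimizing geodesics between points of $\M(a)$ stay in $\{\rho<A\}$, and the segment inequality reads
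\begin{equation}\label{eq:segment}
 \iint_{\M(a)^2}\Big(\int_{\gamma_{xy}}e\Big)\,d\nu\,d\nu\leq C\int_{\M(A)}e\,d\nu .
\end{equation}
We rescale $D$ so that $\log|D|\leq-1$ on $\{r\leq A+2\}$.

\begin{lemma}\label{lem:potential}
For every smooth form $\Xi$ of degree $4N-2$ supported in $\M(A+2)$,
\[ \Big|\int_\M\big(\omega_t-\ddb(\tfrac12\rho^2)\big)\wedge\Xi\Big|\leq Ct^{-1}\|\Xi\|_{C^2}, \]
where $\ddb(\frac12\rho^2)$ is understood as a current and the norm is taken with respect to $g$.
\end{lemma}

\begin{proof}
The Lie derivative of $\omega$ along $\nabla\mu$ is $2\ddb\mu$. By (H2),
\[ \sigma_t^*\omega=\omega+\ddb\int_1^t2(\mu\circ\sigma_\tau)\frac{d\tau}{\tau}. \]
By Proposition \ref{prop:area}, the integral equals $\frac12(t^2-1)\rho^2+\psi_t$ with $0\leq\psi_t\leq2C_0\log t$. Hence
\[ \omega_t-\ddb(\tfrac12\rho^2)=t^{-2}\big(\omega+\ddb(\psi_t-\tfrac12\rho^2)\big), \]
and we integrate by parts.
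\end{proof}

To obtain a rate, we need crude control of the fixed metric $g$ near the discriminant. For $0<\eta<\frac12$, set
\[ U_\eta=\{r<A,\ |D|>\eta\},\qquad U'_\eta=\{r<A+1,\ |D|>\eta/2\}. \]
The Euclidean distance from $U_\eta$ to the complement of $U_\eta'$ is at least $c\eta$. We call a quantity \emph{moderate} if it is bounded by $C\eta^{-C}$. For a Euclidean unit vector $v\in\B$, let $Z_v$ be the vector field on $\M^\circ$ that lifts $v$ and is $g$-orthogonal to the fibers. For a locally Lipschitz function $\varphi$ on $\M^\circ$ we have
\begin{equation}\label{eq:derivative}
 \partial_v\overline\varphi=\overline{Z_v\varphi}+\overline{(\varphi-\overline\varphi\circ H)\,\mathrm{div}_\nu Z_v}.
\end{equation}
Indeed, let $\mathsf m$ be the density of $V\vol_\B$ with respect to Lebesgue measure. Integration by parts on $\M^\circ$ gives $\partial_v(\mathsf m\overline\varphi)=\mathsf m\,\overline{Z_v\varphi+\varphi\,\mathrm{div}_\nu Z_v}$, and the case $\varphi=1$ computes $\partial_v\mathsf m$.

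\begin{lemma}\label{lem:moderate}
Over $U'_\eta$, the fields $Z_v$, the metric $g_\B$ and its inverse have moderate $C^k$-norms for each fixed $k$. The flat diameters of the fibers over $U_\eta'$ are moderate. Moreover,
\[ \nu\big(\M(A)\cap\{|D\circ H|\leq2\eta\}\big)\leq C\eta^c. \]
\end{lemma}

\begin{proof}
The function $D\circ H$ vanishes wherever all maximal minors of $dH$ do. By the Nullstellensatz and compactness, the least singular value of $dH$ over $U_\eta'$ is at least $c\eta^C$. This bounds the derivatives of $Z_v$. By Lemma \ref{lem:average} with $t=1$, the inverse of $g_\B$ is at least $c\eta^C$, and \eqref{eq:derivative} shows that its derivatives are moderate. The same then holds for $g_\B$.

By the implicit function theorem, an intrinsic unit ball in $(\M_b,g)$ has volume at least $c\eta^C$. As $\M_b$ is connected and has volume $V$, its diameter is moderate. The flat metric is comparable to $g|_{\M_b}$ up to a moderate factor, because $|X_\xi|_g=|H^*\xi|_g$. The last claim holds because $|D\circ H|^{-c}$ is locally integrable for small $c$.
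\end{proof}

On $\M^\circ$, let $\|dH\|_t$ be the operator norm of $dH$ from $g_t$ to $g_\B$, and put
\[ e_t=\max(\|dH\|_t-1,0). \]
The first assertion below is known \cite{BH,Hit21}; our proof also fixes its normalization. The pinching of eigenvalues is modeled on an argument of Tosatti--Weinkove--Yang \cite{TWY}.

\begin{prop}\label{prop:horizontal}
The K\"ahler form of $g_\B$ is $\ddb(\frac12r^2)$, and
\[ \int_{\M(A)}e_t^2\,d\nu\leq Ct^{-c}. \]
\end{prop}

\begin{proof}
For a smooth function $\varphi$ on $\B^\circ$, let $G_\varphi$ be the symmetric tensor associated to $\ddb\varphi$, and set $G=G_{r^2/2}$. Since $H$ is holomorphic and $g_t$ is K\"ahler, the Laplacian $\Delta_t$ of $g_t$ satisfies $\Delta_t(\varphi\circ H)=\tr_{g_t}H^*G_\varphi$. By Lemma \ref{lem:average}, the fiberwise mean of this function is $\tr_{g_\B}G_\varphi$. If $\varphi$ has compact support, the same lemma bounds its $L^1$-norm independently of $t$.

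We first show that
\begin{equation}\label{eq:trace}
 \tr_{g_\B}G=2N .
\end{equation}
Since $\sigma_t^*\nu=t^{2N}\nu$, the divergence of $\nabla\mu$ is $2N$. Thus $\mu_t=t^{-2}\mu\circ\sigma_t$ satisfies $\Delta_t\mu_t=2N$. By Proposition \ref{prop:area}, $|\mu_t-\frac12\rho^2|\leq C_0t^{-2}$. For $\zeta\in C_c^\infty(\B^\circ)$, viewed as a function on $\M$, we get
\[ 2N\int\zeta\,d\nu=\int\mu_t\,\Delta_t\zeta\,d\nu=\int\tfrac12\rho^2\Delta_t\zeta\,d\nu+o(1)=\int\zeta\,\tr_{g_\B}G\,d\nu+o(1) \]
as $t\to\infty$. This proves \eqref{eq:trace}.

For $x\in\M^\circ$, let $h_t$ be the quotient of $g_t|_x$ under $dH$. It is an inner product on $T_{H(x)}\B$, with dual norm $\xi\mapsto|H^*\xi|_{g_t}$. Let $\alpha_1,\dots,\alpha_{2N}$ be its eigenvalues with respect to $g_\B$. By Lemma \ref{lem:average},
\begin{equation}\label{eq:inverse}
 \overline{\textstyle\sum_j\alpha_j^{-1}}=2N .
\end{equation}
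On the other hand, $h_t(v,v)\leq g_t(Z_v,Z_v)$. If $Z_j$ are the lifts of a Euclidean orthonormal basis, then $\sum_j\alpha_j\leq\sum_{j,l}g_\B^{jl}\,g_t(Z_j,Z_l)$.

Choose $0\leq\zeta\leq1$ with moderate derivatives, supported in $U_\eta'$ and equal to one on $U_\eta$. The integral of $\zeta\sum g_\B^{jl}g_t(Z_j,Z_l)$ is the pairing of $\omega_t$ with a test form of moderate $C^2$-norm. Lemma \ref{lem:potential} and \eqref{eq:trace} give
\[ \int\zeta\sum_j\alpha_j\,d\nu\leq2N\int\zeta\,d\nu+C\eta^{-C}t^{-1}. \]
Together with \eqref{eq:inverse}, this yields
\begin{equation}\label{eq:pinch}
 \int\zeta\sum_j\big(\alpha_j^{1/2}-\alpha_j^{-1/2}\big)^2d\nu\leq C\eta^{-C}t^{-1}.
\end{equation}

Now $\|dH\|_t=\max_j\alpha_j^{-1/2}$, so $e_t^2$ is at most the sum in \eqref{eq:pinch}. It is also at most $\sum_j\alpha_j^{-1}$. We use the first bound over $U_\eta$, and the second with \eqref{eq:inverse} and Lemma \ref{lem:moderate} elsewhere. This gives
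\[ \int_{\M(A)}e_t^2\,d\nu\leq C\eta^{-C}t^{-1}+C\eta^c. \]
Taking $\eta$ to be a small power of $1/t$ proves the estimate.

Finally, \eqref{eq:pinch} shows that $h_t\to g_\B$ in measure on $\M(A)$. We pass to the limit in $h_t(v,v)\leq g_t(Z_v,Z_v)$ against nonnegative test functions, using Fatou's lemma and Lemma \ref{lem:potential}. This gives $g_\B\leq G$ on $\{r<A\}$, so $g_\B=G$ there by \eqref{eq:trace}. Both tensors are homogeneous of degree two, the first by Lemma \ref{lem:average}, so they agree on $\B^\circ$.
\end{proof}

As $r^2$ is homogeneous under $\C^*$, the $g_\B$-gradient of $\frac12r^2$ is the generator of the scaling action. Hence $g_\B$ is a Riemannian cone with radial function $r$. Let $\dist_\B$ be its path metric on $\B^\circ$. For the upper bound in the next lemma we use Yang Li's observation that a H\"older potential yields a H\"older distance function \cite{YLi}.

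\begin{lemma}\label{lem:Holder}
For $b,b'\in\B^\circ\cap\{r\leq A\}$,
\[ c|b-b'|\leq\dist_\B(b,b')\leq C|b-b'|^{1/(2n)}. \]
The completion of $\B^\circ$ is $\B$ with its usual topology, and for $x,y\in\M(a)$,
\begin{equation}\label{eq:equi}
 \dist_\B(H(x),H(y))\leq C\dist_t(x,y)^{1/(2n)}.
\end{equation}
\end{lemma}

\begin{proof}
The components of $H$ are $g_t$-harmonic. By Lemma \ref{lem:radial}, they are uniformly bounded on unit $g_t$-balls centered in $\M(A+1)$. The gradient estimate gives $|H^*\xi|_{g_t}\leq C|\xi|$ on $\M(A+1)$. Hence $|H(x)-H(y)|\leq C\dist_t(x,y)$ on $\M(a)$. By Lemma \ref{lem:average}, $g_\B$ dominates a multiple of the Euclidean metric on $\{r\leq A+1\}$. A path from $b$ that leaves this set has length at least one, so the lower bound follows.

The function $r^2$ is continuous on $\B$ and plurisubharmonic on $\B^\circ$, hence plurisubharmonic on $\B$. Fix $b_0\in\B^\circ$ and $L>0$, and let $u=\min(\dist_\B(b_0,\cdot),L)$. In Euclidean terms, $|\nabla u|^2\leq\tr g_\B=\Delta(\frac12r^2)$ on $\B^\circ$. On a Euclidean ball $Q_s$ of radius $s$ in a fixed bounded set, integration against a cutoff gives
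\[ \int_{Q_s\cap\B^\circ}|\nabla u|^2\leq Cs^{2N-2}\operatorname*{osc}_{Q_{2s}}r^2\leq Cs^{2N-2+1/n}. \]
The discriminant has real codimension two, so $u\in W^{1,2}_{\mathrm{loc}}(\B)$. By Morrey's lemma \cite[Theorem 7.19]{GT}, $u$ is $\frac1{2n}$-H\"older, with a constant independent of $b_0$ and $L$. This proves the upper bound.

The statement about the completion follows by scaling, since $r$ is bounded on Cauchy sequences. Combining the upper bound with the Lipschitz estimate for $H$ gives \eqref{eq:equi}.
\end{proof}

We can already compute the volume growth.

\begin{prop}\label{prop:volume}
Let $W=\prod_{k=2}^nk^{(2k-1)|\chi|/2}$. For the metric $g$,
\[ \nu(\Ball(o,R))=\frac{\pi^NV}{N!\,W}R^{2N}+O(R^{2N-1}). \]
\end{prop}

\begin{proof}
By Lemma \ref{lem:radial}, the ball lies between $\M(R-C_1-1)$ and $\M(R)$. Since $\nu(\M(R))=VR^{2N}\vol_\B\{r<1\}$, it remains to compute $\vol_\B\{r<1\}$.

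Choose linear coordinates on $\B$ of weights $w_1,\dots,w_N$. By Riemann--Roch, the map $P(z)=(z_1^{w_1},\dots,z_N^{w_N})$ from $\C^N$ to $\B$ has degree $W$. The function $u=r\circ P$ is the Minkowski functional of the bounded balanced pseudoconvex domain $\{u^2<1\}$. Therefore $\log u$ is plurisubharmonic, and $\log u=\log|z|+O(1)$.

By homogeneity and \cite[III.5.5]{Dem}, the quantity $\pi^{-N}\int_{u<1}(\ddb(\frac12u^2))^N$ is the Lelong number of the current $1$ for the weight $\log u$. Weights whose ratio tends to one at the pole have the same Lelong numbers \cite[III.7.1]{Dem}, so this number is $1$. The Monge--Amp\`ere measure of a locally bounded plurisubharmonic function gives no mass to a hypersurface. By Proposition \ref{prop:horizontal}, we conclude that $W\vol_\B\{r<1\}=\pi^N/N!$.
\end{proof}

The next lemma turns integral estimates into uniform ones.

\begin{lemma}\label{lem:upgrade}
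Let $0\leq F\leq L$ be a function on $\M(a)^2$ that is $\frac1{2n}$-H\"older with constant $L$ in each variable, with respect to $\dist_t$. Then
\[ \sup_{\M(1)^2}F\leq C\Big(\iint_{\M(a)^2}F\,d\nu\,d\nu\Big)^{c}, \]
where $C$ may depend on $L$.
\end{lemma}

\begin{proof}
The set $\M(1)$ has bounded $\dist_t$-diameter and fixed positive measure. By the Bishop--Gromov inequality, a $g_t$-ball of radius $s\leq1$ centered in $\M(1)$ has measure at least $cs^{4N}$. If $F(x,y)=\delta$ at a point of $\M(1)^2$, then $F\geq\delta/2$ on the product of the balls of radius $c\delta^{2n}$ about $x$ and $y$. The integral is thus at least $c\delta^{1+16nN}$.
\end{proof}

The last ingredient says that Lipschitz functions on $\M$ almost descend to the base.

\begin{lemma}\label{lem:descend}
There is $c_0>0$ with the following property. Let $t$ be large, let $\eta=t^{-c_0}$, and let $u$ be $1$-Lipschitz for $\dist_t$. Then there is a smooth function $f$ on $U_\eta$ with
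\[ |df|_\B\leq1+C\eta,\qquad\int_{H^{-1}(U_\eta)}|u-f\circ H|\,d\nu\leq C\eta . \]
\end{lemma}

\begin{proof}
For now let $\eta$ be arbitrary. Let $b\in U_\eta'$, and let $X$ be an invariant vector field on $\M_b$, with flow $x\mapsto x+\tau X$. Then
\[ |u(x+X)-u(x)|\leq\int_0^1|X|_{g_t}(x+\tau X)\,d\tau . \]
By Lemma \ref{lem:average}, the mean over $x$ of the right side is at most $t^{-1}|X|_{\mathrm{flat}}$. Every translation arises from an $X$ of length at most the flat diameter. Averaging over translations and using Lemma \ref{lem:moderate}, we find
\begin{equation}\label{eq:fiber}
 \overline{|u-\overline u\circ H|}\leq C\eta^{-C}t^{-1}\quad\text{on }U'_\eta .
\end{equation}
Set $q_v=\overline{g_t(Z_v,Z_v)}$. By \eqref{eq:derivative} and \eqref{eq:fiber}, almost everywhere on $U'_\eta$,
\begin{equation}\label{eq:gradient}
 |\partial_v\overline u|\leq q_v^{1/2}+C\eta^{-C}t^{-1}.
\end{equation}

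Let $\vartheta_s$ be a standard mollifier on $\B$ of radius $s\leq c\eta$, and define $f=\overline u*\vartheta_s$ on $U_\eta$. For $b\in U_\eta$,
\[ (q_v*\vartheta_s)(b)=\int_\M g_t(Z_v,Z_v)\,\frac{\vartheta_s(b-H)}{\mathsf m\circ H}\,d\nu . \]
This is the pairing of $\omega_t$ with a test form of $C^2$-norm at most $C(\eta s)^{-C}$. By Lemma \ref{lem:potential} and Proposition \ref{prop:horizontal}, it differs from $(|v|_\B^2*\vartheta_s)(b)$ by at most $C(\eta s)^{-C}t^{-1}$. The latter differs from $|v|^2_\B$ at $b$ by at most $C\eta^{-C}s$. From \eqref{eq:gradient} and Jensen's inequality we obtain
\[ |df|_\B\leq1+C\eta^{-C}\big(s+s^{-C}t^{-1}\big). \]

Lemma \ref{lem:potential}, applied to a fixed test form, bounds $\int_{\M(A+1)}\tr_gg_t\,d\nu$ independently of $t$. By \eqref{eq:gradient}, the Euclidean gradient of $\overline u$ thus has moderate $L^1$-norm on $U'_\eta$. Hence $\int_{U_\eta}|\overline u-f|\,d\!\vol_\B\leq C\eta^{-C}s$. We now take $s$ to be a large power of $\eta$, and then $c_0$ small. Together with \eqref{eq:fiber}, this gives both estimates.
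\end{proof}

We are ready to compare the distance functions.

\begin{thm}\label{thm:main}
There is $\varepsilon>0$ such that, for all $t\geq1$ and $x,y\in\M(1)$,
\[ \big|\dist_t(x,y)-\dist_\B(H(x),H(y))\big|\leq Ct^{-\varepsilon}. \]
The discriminant has Hausdorff dimension at most $2N-2$ for $\dist_\B$.

Consequently, Theorem \ref{thm:A} holds.
\end{thm}

\begin{proof}
We may assume that $t$ is large. We regard functions on $\B$, or on $\B^2$, as functions on $\M$, or on $\M^2$, by composing with $H$.

\medskip
\textbf{Step 1}: \emph{The lower bound for $\dist_t$.}
For almost every pair in $\M(a)^2$, the $g_t$-geodesic $\gamma_{xy}$ lies in $\M^\circ$, and then
\begin{equation}\label{eq:length}
 \dist_\B(x,y)\leq\mathrm{length}_\B(H\circ\gamma_{xy})\leq\dist_t(x,y)+\int_{\gamma_{xy}}e_t .
\end{equation}
By \eqref{eq:segment} and Proposition \ref{prop:horizontal}, the last term has integral at most $Ct^{-c}$ over $\M(a)^2$. By \eqref{eq:equi}, Lemma \ref{lem:upgrade} applies to $\max(\dist_\B-\dist_t,0)$. Hence $\dist_\B\leq\dist_t+Ct^{-c}$ on $\M(1)^2$.

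\medskip
\textbf{Step 2}: \emph{The upper bound for $\dist_t$.}
Let $\delta_\eta(b,b')$ be the infimum of the $g_\B$-lengths of paths from $b$ to $b'$ inside $U_\eta$, or $\infty$ if there is no such path. Put
\[ \Theta(\eta)=\iint_{\M(a)^2}\min(1,\delta_\eta-\dist_\B)\,d\nu\,d\nu . \]
A nearly minimizing path in $\B^\circ$ between two points of $\{r\leq a\}$ lies in some $U_\eta$. By dominated convergence, $\Theta(\eta)\to0$ as $\eta\to0$.

Let $u$ be $1$-Lipschitz for $\dist_t$, and take $\eta=t^{-c_0}$ and $f$ from Lemma \ref{lem:descend}. The function
\[ F(x,y)=\max\big(|u(x)-u(y)|-\dist_\B(x,y),\,0\big) \]
is uniformly bounded on $\M(a)^2$. Wherever $\delta_\eta-\dist_\B<1$, it satisfies
\[ F(x,y)\leq|u-f|(x)+|u-f|(y)+(\delta_\eta-\dist_\B)(x,y)+C\eta . \]
Its integral over $\M(a)^2$ is therefore at most $C(\eta+\Theta(\eta))$. We apply Lemma \ref{lem:upgrade}, taking for $u$ the distance to a given point of $\M(1)$. This gives
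\begin{equation}\label{eq:upper}
 \dist_t\leq\dist_\B+C\big(t^{-c_0}+\Theta(t^{-c_0})\big)^c\quad\text{on }\M(1)^2 .
\end{equation}
With Step 1, we see that $\dist_t\to\dist_\B$ uniformly on $\M(1)^2$. By scaling, the convergence is uniform on every $\M(s)^2$.

\medskip
\textbf{Step 3}: \emph{The rate.}
We show that $\Theta(\eta)\leq C\eta^c$. As in \cite{STZ}, a logarithmic cutoff keeps most geodesics away from the discriminant. On $\{r<A+2\}$, let $\beta=\log(-\log|D|)$. Then $-\beta$ is plurisubharmonic, and $\ddb(-\beta)=i\partial\beta\wedge\bar\partial\beta$ on $\B^\circ$. Since $r^2$ is continuous and plurisubharmonic, the measure $\ddb(-\beta)\wedge(\ddb r^2)^{N-1}$ is locally finite \cite[III.3]{Dem}. By Lemma \ref{lem:average},
\begin{equation}\label{eq:energy}
 \int_{\M(A)}|d\beta|^2_{g_t}\,d\nu=V\int_{\{r\leq A\}}|d\beta|^2_\B\,d\!\vol_\B<\infty,
\end{equation}
and this number does not depend on $t$.

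Fix $\eta$. Let $e$ equal $\big|d\log|D|\big|_{g_t}$ on $\{\eta\leq|D|\leq2\eta\}$ and zero elsewhere. Then $e\leq\log(1/\eta)|d\beta|_{g_t}$. By the Cauchy--Schwarz inequality, \eqref{eq:energy} and Lemma \ref{lem:moderate}, we have $\int_{\M(A)}e\,d\nu\leq C\eta^c$. Along a path from $\{|D|>2\eta\}$ to $\{|D|\leq\eta\}$, the integral of $e$ is at least $\log2$. By \eqref{eq:segment}, it follows that $H\circ\gamma_{xy}$ lies in $U_\eta$ outside a set of pairs of measure at most $C\eta^c$.

Now let $t\to\infty$ with $\eta$ fixed. By \eqref{eq:length} and Step 2, the length of $H\circ\gamma_{xy}$ converges in measure to $\dist_\B(x,y)$. Hence
\begin{equation}\label{eq:convex}
 (\nu\times\nu)\big(\M(a)^2\cap\{\delta_\eta>\dist_\B\}\big)\leq C\eta^c .
\end{equation}
Thus $\Theta(\eta)\leq C\eta^c$, and \eqref{eq:upper} completes the proof of the distance estimate.

\medskip
\textbf{Step 4}: \emph{The discriminant.}
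By \eqref{eq:convex}, scaling and the Arzel\`a--Ascoli theorem, almost every pair of points of $\B$ is joined by a minimizing geodesic inside $\B^\circ$. As $g_\B$ has nonnegative Ricci curvature, the usual proof of the Bishop--Gromov inequality applies at almost every center. Comparing with large balls in the cone, and approximating arbitrary centers, we find that $\vol_\B$ is doubling and that $\vol_\B\Ball(b,s)\geq cs^{2N}$ for all $b$ and $s$.

Let $r(b)\leq1$ and $s\leq\frac15$. For $t$ large, the $g_t$-ball of radius $2s$ about a point of $H^{-1}(b)$ contains $H^{-1}(\Ball(b,s))$, and its double lies in $H^{-1}(\Ball(b,5s))$. We apply the segment inequality to $|d\beta|_{g_t}$ on this ball. By the Cauchy--Schwarz inequality and Lemma \ref{lem:average}, the mean oscillation of $\beta$ on $\Ball(b,s)$ is at most
\[ C\Big(s^{2-2N}\int_{\Ball(b,5s)}|d\beta|_\B^2\,d\!\vol_\B\Big)^{1/2}. \]
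If $D(b)=0$, the means of $\beta$ on $\Ball(b,2^{-j})$ tend to infinity. By doubling, these oscillations are then not summable over dyadic scales. So, for every $\kappa>0$,
\[ \limsup_{s\to0}\ s^{-(2N-2+\kappa)}\int_{\Ball(b,s)}|d\beta|^2_\B\,d\!\vol_\B=\infty . \]
By \eqref{eq:energy} and the Vitali covering lemma, $\{D=0,\ r\leq1\}$ has zero Hausdorff measure in dimension $2N-2+\kappa$. Scaling gives the same for the whole discriminant.

\medskip
\textbf{Step 5}: \emph{Conclusion.}
The link $\{r=1\}$ is homeomorphic to $S^{2N-1}$, since $r$ is continuous and homogeneous for an action with positive weights. Part (i) of Theorem \ref{thm:A} thus follows from Lemma \ref{lem:Holder} and Step 4. Part (iii) is Proposition \ref{prop:volume}; a change of center only affects the error term.

For (ii), a Higgs field of norm at most $R$ has $\rho\leq R$. We apply the distance estimate with $t=R$ to $\sigma_{1/R}x$ and $\sigma_{1/R}y$, and multiply by $R$. Finally, $H$ is surjective and Lemma \ref{lem:radial} compares balls with the sets $\M(s)$. Hence $(\M,t^{-2}g,o)$ converges to $(\B,\dist_\B,0)$ in the pointed Gromov--Hausdorff topology as $t\to\infty$.
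\end{proof}

\end{document}
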